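\documentclass{amsart}
\usepackage{amssymb,a4wide,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\tr}[1]{{}^t\!#1}
\newcommand{\bs}{{\boldsymbol{\sigma}}}
\newcommand{\bt}{{\boldsymbol{\tau}}}
\newcommand{\ba}{\boldsymbol{\alpha}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bl}{\mathbf{l}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
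\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}

\title{A one-or-infinity law for balanced $S$-adic shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider primitive $S$-adic shifts with balanced language and rationally independent letter frequencies. We prove that the map from such a shift onto its maximal equicontinuous factor is either almost one-to-one or has only infinite fibers. No recurrence, unimodularity, or coincidence condition is imposed on the directive sequence. The same alternative holds for minimal Cantor systems of topological rank~$d$ with $d$ rationally independent additive eigenvalues. We derive a criterion for pure discrete spectrum that applies to individual, possibly non-recurrent, directive sequences. As a special case, unimodularity and coincidence can be dropped from the discrete spectrum theorem of Berth\'e, Steiner, and Thuswaldner. Examples on two letters show that infinite fibers occur, even for recurrent directive sequences, and that an almost one-to-one factor map need not be a measurable conjugacy, even under uniform balance.
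\end{abstract}

\maketitle

\section{Introduction}

Since Rauzy's study of the Tribonacci substitution~\cite{Rauzy}, shifts generated by Pisot substitutions have been viewed as codings of group translations. The factor map onto the translation is known to have finite fibers. The Pisot substitution conjecture amounts to saying that, in the irreducible case, almost all of these fibers are single points; see~\cite{BKw,ABBLS}. This paper shows that the step from a finite fiber to a one-point fiber requires no self-similarity, not even in an approximate or statistical form.

Our starting point is the work of Berth\'e, Steiner, and Thuswaldner~\cite{BST} on \emph{$S$-adic shifts}, which are generated by a sequence of substitutions. Their main theorem \cite[Theorem~3.1]{BST} concerns primitive, algebraically irreducible sequences of unimodular substitutions in which every initial block reappears in front of a tail with $C$-balanced language, for a fixed~$C$. It provides a multiple tiling by Rauzy fractals and a toral factor. If a geometric coincidence condition holds as well, then the fractals tile and the shift is measurably conjugate to this factor. Their $S$-adic Pisot conjecture \cite[Conjecture~3.5]{BST} predicts the same conclusion for all primitive, algebraically irreducible, recurrent unimodular sequences with balanced language.

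The coincidence condition was verified on two letters in~\cite{BMST}. On larger alphabets, the metric results of \cite{BST23,FN} transfer coincidences from one well-behaved member of a family to almost all members. A criterion of this kind that allows non-unimodular substitutions is given in~\cite{BMNST}. According to \cite[Remark~1.1]{BMNST}, several proofs of the Pisot conjecture, for substitutions and in an $S$-adic setting, have very recently been put forward. We have not examined those manuscripts and use nothing from them. Our results contain the stationary, recurrent, and metric cases, but we claim no priority for these. Our subject is directive sequences that need not repeat any block.

\subsection*{Main results}
Theorem~\ref{t:1} assumes only primitivity, balance, and rational independence of the letter frequencies. It identifies the maximal equicontinuous factor and states that the least cardinality of a fiber is $1$ or~$\infty$. It is~$1$ whenever the balance constants and the ratios of the tower heights are bounded along some subsequence of levels. The substitutions may be pairwise distinct, with arbitrary lengths and determinants. Theorem~\ref{t:2} is an intrinsic version for minimal Cantor systems, in terms of topological rank or factor complexity.

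Theorem~\ref{t:3} gives measurable conjugacy as soon as the directive sequence accumulates on a sequence of the above kind. Theorem~\ref{t:4} marks the limits of these results. Infinite fibers occur under the hypotheses of the $S$-adic Pisot conjecture, which is therefore false as stated. Moreover, Theorem~\ref{t:1} yields almost one-to-one factor maps in cases where tiling and measurable conjugacy both fail. Thus it reaches sequences to which no tiling theorem can apply.

\subsection*{Method}
Consider the linear span of $H$ consecutive translates of finitely many functions that are constant on the levels of $d$ towers. Its dimension is at most $(d-1)H+O(1)$. Summation along a finite fiber leaves dimension at least $(d-1)H$, by the independence of the frequencies. We show that these two bounds remain asymptotically equal after localizing to a ball of the equicontinuous factor. A function that separates two points of the fiber, and locally sums to zero, then satisfies so many linear relations that it must be locally almost periodic. This is impossible.

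The lower bound is akin to Tijdeman's theorem on factor complexity~\cite{Tijdeman} and its algebraic proof by Andrieu and Cassaigne; see~\cite{Andrieu}. Deducing periodicity from annihilating polynomials follows an idea of Kari and Szabados~\cite{KS}. Our local version of it, Lemma~\ref{l:thin}, combines a compactness argument on directions, as in~\cite{BL}, with Minkowski sums of Newton polytopes, as used for sparse resultants~\cite{CE}.

\section{Basic definitions and notation}

\subsection{Substitutions and $S$-adic shifts}
We mostly follow the notation of~\cite{BST}. Let $\cA=\{1,\dots,d\}$ with $d\ge2$. A \emph{substitution} $\sigma$ is a non-erasing endomorphism of~$\cA^*$. We write $\bl(w)\in\NN^d$ for the vector counting the letters of a word~$w$. The \emph{incidence matrix} $M_\sigma$ has columns $\bl(\sigma(i))$, and $\sigma$ is \emph{unimodular} if $|\det M_\sigma|=1$. It is \emph{proper} if all words $\sigma(i)$ have the same first letter and the same last letter. We set $\be_i=\bl(i)$ and $\one=\sum_i\be_i$. The maximum norm is denoted by $\|\cdot\|$.

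For a \emph{directive sequence} $\bs=(\sigma_n)_{n\in\NN}$ of substitutions, put $\sigma_{[k,n)}=\sigma_k\cdots\sigma_{n-1}$, with incidence matrix $M_{[k,n)}$. The vector $\bh_n=\tr{M}_{[0,n)}\one$ has coordinates $h_n(i)=|\sigma_{[0,n)}(i)|$. The language $\cL_\bs^{(k)}$ consists of the factors of the words $\sigma_{[k,n)}(i)$. It defines a two-sided shift $(X_\bs^{(k)},\Sigma)$. We omit the superscript when $k=0$.

The sequence $\bs$ is \emph{primitive} if for each $k$ some $M_{[k,n)}$ is positive. Then $\min_ih_n(i)\to\infty$, and each $X_\bs^{(k)}$ is minimal with language $\cL_\bs^{(k)}$ \cite[Theorem~5.2]{BD}. The sequence is \emph{algebraically irreducible} if for each $k$ the characteristic polynomial of $M_{[k,n)}$ is irreducible for all large~$n$. It is \emph{recurrent} if each of its blocks occurs infinitely often.

\subsection{Balance and letter frequencies}
A language is \emph{$C$-balanced} if $\|\bl(w)-\bl(w')\|\le C$ for any two of its words of equal length. It is \emph{balanced} if this holds for some~$C$. If $\bs$ is primitive and $\cL_\bs$ is $C$-balanced, then there is a letter frequency vector~$\bu$, and
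\begin{equation}\label{e:bal}
\|\bl(w)-|w|\,\bu\|\le C\qquad(w\in\cL_\bs);
\end{equation}
see the proof of \cite[Lemma~4.1]{BST}. Let $\pi\by=\by-\langle\one,\by\rangle\bu$ be the projection onto $\one^\bot$ along~$\bu$.

Conversely, each prefix of $\sigma_{[0,n)}(i)$ has the form $\sigma_{[0,n-1)}(p_{n-1})\cdots\sigma_0(p_1)\,p_0$, where $p_k$ is a prefix of some~$\sigma_k(j)$. Hence, if the projection $\pi$ along a probability vector $\bu$ satisfies
\begin{equation}\label{e:sum}
c=\sum_{n\in\NN}\max\big\{\|\pi M_{[0,n)}\bl(p)\|:\ p\text{ is a prefix of some }\sigma_n(j)\big\}<\infty,
\end{equation}
then $\cL_\bs$ is $4c$-balanced with frequency vector~$\bu$. Note also that, for primitive~$\bs$, balance of some $\cL_\bs^{(n)}$ implies balance of~$\cL_\bs$, because the abelianizations stay at bounded distance from a line.

\begin{definition}
A directive sequence $\bs$ has \emph{Property PBI} if it is Primitive, $\cL_\bs$ is Balanced, and the coordinates of $\bu$ are rationally Independent. A level $n\in\NN$ is \emph{$C$-regular} for $\bs$ if $\cL_\bs^{(n)}$ is $C$-balanced and $\max_ih_n(i)\le C\min_ih_n(i)$.
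\end{definition}

By \cite[Lemma~4.2]{BST}, which does not assume unimodularity, a primitive and algebraically irreducible sequence with balanced language has Property PBI. The condition on the heights at level $n$ holds whenever some $M_{[k,n)}$ has all its entries in $[1,C]$.

\subsection{Group translations and Rauzy fractals}\label{s:group}
Let $\bs$ have Property PBI. The vector $\bu$ lies in the image of $M_{[0,n)}$ and in no proper rational subspace, so all incidence matrices are invertible. Put $\bu^{(n)}=M_{[0,n)}^{-1}\bu$. Applying \eqref{e:bal} to $\sigma_{[0,n)}(w)$ shows that $\cL_\bs^{(n)}$ is balanced, with frequency vector proportional to~$\bu^{(n)}$. The coordinates of $\bu^{(n)}$ are positive and rationally independent, and $\langle\bh_n,\bu^{(n)}\rangle=1$. Define compact groups
\[
K_n=\{\by\in\RR^d:\langle\one,\by\rangle\in\ZZ\}\big/M_{[0,n)}\ZZ^d,\qquad K_\bs=\varprojlim K_n.
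\]
The matrix $M_{[0,n)}^{-1}$ identifies $K_n$ with the subgroup of $\TT^d=\RR^d/\ZZ^d$ annihilated by~$\bh_n$. For $\by\in\ZZ^d$, we have $\langle\by,\bu^{(n)}\rangle\in\ZZ$ only if $\by\in\ZZ\bh_n$. Thus the translation by $\bu$ is minimal on each $K_n$ and on~$K_\bs$. In the unimodular case, $K_\bs\simeq\one^\bot/(\ZZ^d\cap\one^\bot)\simeq\TT^{d-1}$.

A \emph{limit word} is a word $\omega^{(0)}\in\cA^\NN$ for which there are $\omega^{(n)}\in\cA^\NN$ with $\omega^{(n)}=\sigma_n(\omega^{(n+1)})$ for all~$n$. The \emph{Rauzy fractal} $\cR$ is the union of the subtiles
\[
\cR(i)=\overline{\{\pi\,\bl(p):\ p\,i\text{ is a prefix of a limit word}\}}\qquad(i\in\cA).
\]
The collection $\cC_\one=\{\bz+\cR(i):\bz\in\ZZ^d\cap\one^\bot,\ i\in\cA\}$ is a \emph{tiling} if each tile is the closure of its interior and almost every point of $\one^\bot$ lies in exactly one tile.

\subsection{Equicontinuous factors}
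Let $(X,T)$ be a minimal system. A real number $\beta$ is an \emph{additive eigenvalue} if there is a continuous \emph{eigenfunction} $F:X\to\RR/\ZZ$ with $F\circ T=F+\beta$. The map $\Phi$ onto the \emph{maximal equicontinuous factor} identifies exactly the points that no eigenfunction separates. A continuous real function $F$ factors through $\Phi$ if $\{F\circ T^k:k\in\ZZ\}$ is totally bounded in the uniform norm. See~\cite{Auslander} for these facts.

The map $\Phi$ is \emph{almost one-to-one} if some fiber is a single point. Such fibers then lie over a dense $G_\delta$ set. If they lie over a set of full Haar measure, then $(X,T)$ is uniquely ergodic and $\Phi$ is a measurable conjugacy, so the spectrum is purely discrete. Since $\Phi$ identifies asymptotic points, both properties pass from $X_\bs$ to the one-sided shift used in~\cite{BST}.

\section{Main results}

\subsection{General results on fibers}

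\begin{theorem}\label{t:1}
Let $\bs$ be a directive sequence with Property PBI.
\begin{enumerate}
\item[(i)] The maximal equicontinuous factor of $(X_\bs,\Sigma)$ is the translation by $\bu$ on~$K_\bs$.
\item[(ii)] Either the factor map $\Phi:X_\bs\to K_\bs$ is almost one-to-one, or all its fibers are infinite.
\item[(iii)] If, for some~$C$, infinitely many levels are $C$-regular, then $\Phi$ is almost one-to-one.
\item[(iv)] Each $\cR(i)$ is compact and is the closure of its interior. If $\bs$ is unimodular and $\Phi$ has a finite fiber, then the tiles of $\cC_\one$ cover $\one^\bot$ and have pairwise disjoint interiors.
\end{enumerate}
\end{theorem}

For a minimal Cantor system $(X,T)$, the space $C(X,\QQ)$ of locally constant rational functions is a $\QQ[t,t^{-1}]$-module via $tf=f\circ T$. The \emph{rank} of a submodule is the maximal number of its elements that are independent over this ring.

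\begin{theorem}\label{t:2}
Let $d\ge2$, and let $(X,T)$ be a minimal Cantor system with rationally independent additive eigenvalues $1,\beta_1,\dots,\beta_{d-1}$. Assume that $C(X,\QQ)$ has rank at most $d-1$. Then the map onto the maximal equicontinuous factor is almost one-to-one or has only infinite fibers.

The rank assumption holds if $(X,T)$ has topological rank at most~$d$. It also holds if $X$ is a shift whose factor complexity satisfies $\liminf_np_X(n)/n<d$.
\end{theorem}

\subsection{Pure discrete spectrum}
In the next theorem, the blocks that repeat in $\bs$ come from a second sequence~$\bt$. No spectral or coincidence property of $\bt$ is assumed.

\begin{theorem}\label{t:3}
Let $\bs$ be a directive sequence with invertible incidence matrices, and let $\bt$ have Property PBI. Assume that there are $C$ and infinitely many $C$-regular levels $\ell$ of $\bt$ for each of which
\begin{equation}\label{e:acc}
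(\sigma_n,\dots,\sigma_{n+\ell-1})=(\tau_0,\dots,\tau_{\ell-1})\quad\text{and}\quad\cL_\bs^{(n+\ell)}\text{ is $C$-balanced}
\end{equation}
holds for infinitely many~$n$. Then $\bs$ has Property PBI, and Haar almost every fiber of $\Phi$ is a single point. In particular, $(X_\bs,\Sigma)$ is uniquely ergodic and measurably conjugate to the translation by $\bu$ on~$K_\bs$.

If $\bs$ is unimodular, then moreover $\cC_\one$ is a tiling, and each $\cR(i)$ is a bounded remainder set with boundary of measure zero.
\end{theorem}

\begin{corollary}\label{c:1}
The conclusions of Theorem~\ref{t:3} hold for the following directive sequences.
\begin{enumerate}
\item[(a)] Every primitive and algebraically irreducible $\bs$ for which there is $C$ such that, for each~$\ell$, \eqref{e:acc} holds with $\bt=\bs$ and some $n\ge1$.
\item[(b)] Every $\bs$ whose substitutions share a primitive incidence matrix, the characteristic polynomial of which is the minimal polynomial of a Pisot number.
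\item[(c)] Every $\bs$ over a finite set of proper substitutions with positive invertible incidence matrices such that, for some~$C$, the set of $n$ with $C$-balanced $\cL_\bs^{(n)}$ has positive upper density.
\item[(d)] Almost every $\bs$ with Property PBI, for any shift invariant probability measure on the space of directive sequences.
\end{enumerate}
\end{corollary}

The hypotheses in (a) are those of \cite[Theorem~3.1]{BST} with unimodularity removed. In the unimodular case we obtain the tiling on which assertions (vi)--(viii) of that theorem depend, and hence the geometric coincidence condition by its assertion~(v). Case (b) is the setting of~\cite{AMS} and includes constant sequences. Case (c) is a partial answer to the question on linearly recurrent shifts raised in \cite[Remark~3.6]{BST}. Neither (b) nor (c) requires recurrence.

\subsection{Sharpness}

\begin{theorem}\label{t:4}
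For each of the following properties, there is a primitive and algebraically irreducible sequence $\bs$ of unimodular substitutions on two letters, with balanced language, that has this property.
\begin{enumerate}
\item[(i)] The sequence $\bs$ is recurrent, all fibers of $\Phi$ are infinite, and $\cC_\one$ is not a tiling.
\item[(ii)] All levels are $C$-regular for some~$C$, so that $\Phi$ is almost one-to-one. However, $\Phi$ is not a measurable conjugacy for any invariant measure, and $\cC_\one$ is not a tiling.
\end{enumerate}
\end{theorem}

Thus neither uniform balance nor recurrence can simply be omitted from Corollary~\ref{c:1}~(a).

\begin{remark}
Both examples use infinitely many substitutions. We do not settle the linearly recurrent case of \cite[Conjecture~3.5]{BST} in full. In the setting of Corollary~\ref{c:1}~(c), the remaining case is that the balance constants tend to infinity in density.
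\end{remark}

\section{Convergence properties and the equicontinuous factor}

Throughout this section, $\bs$ has Property PBI and $X=X_\bs$.

\subsection{Towers and strong convergence}
A substitution with invertible incidence matrix is recognizable at aperiodic points \cite[Theorem~3.1]{BSTY}, and $X$ has no periodic point since $\bu\notin\QQ^d$. This means that each $x\in X$ has a unique representation
\[
x=\Sigma^{k_n(x)}\sigma_{[0,n)}(x^{(n)}),\qquad x^{(n)}\in X_\bs^{(n)},\quad0\le k_n(x)<h_n(x^{(n)}_0).
\]
Let $B_n(i)=\{x:k_n(x)=0,\ x_0^{(n)}=i\}$ and $B_n=\bigcup_iB_n(i)$. The sets $\Sigma^kB_n(i)$, $0\le k<h_n(i)$, form a clopen partition $\mathcal P_n$ of~$X$. The partition $\mathcal P_{n+1}$ refines $\mathcal P_n$, and $B_{n+1}\subset B_n$. Fix $x^*\in\bigcap_nB_n$.

On a minimal system, a continuous function with bounded Birkhoff sums is the coboundary of a continuous function~\cite{GH}. By \eqref{e:bal}, there is thus a continuous map $\varphi:X\to\one^\bot$ with
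\begin{equation}\label{e:phi}
\varphi(\Sigma x)=\varphi(x)+\pi\be_{x_0},\qquad\varphi(x^*)=\mathbf0.
\end{equation}
The next lemma removes recurrence from \cite[Proposition~4.3]{BST}. For the role of the graph of two-letter words in such arguments, see \cite{Host,BCE}.

\begin{lemma}\label{l:osc}
Let $F$ be a continuous map from $X$ to a Euclidean space or a torus such that $F(\Sigma x)-F(x)$ depends only on~$x_0$. Then $\operatorname{diam}F(B_n)\to0$. In particular,
\begin{equation}\label{e:strong}
\max_{x\in B_n}\|\varphi(x)\|\to0\qquad\text{and}\qquad\|\pi M_{[0,n)}\|\to0.
\end{equation}
\end{lemma}

\begin{proof}
Given $\varepsilon>0$, choose $L$ such that points agreeing on $[-L,L]$ have $\varepsilon$-close images. If $x$ and $x'$ agree on $[0,2L]$, then $F(x)-F(x')=F(\Sigma^Lx)-F(\Sigma^Lx')$, so their images are $\varepsilon$-close. The same holds if they agree on $[-2L-1,-1]$.

Consider the bipartite graph on two copies of $\cA$ whose edges are the words $ij\in\cL_\bs^{(n)}$. Let $I$ and $J$ be the sets of left and right vertices of a component. For $y\in X_\bs^{(n)}$ we have $y_{k-1}\in I$ if and only if $y_k\in J$. Hence $\sum_{i\in I}u_i^{(n)}=\sum_{j\in J}u_j^{(n)}$, and $I=J$ by rational independence. A letter of $I$ is then always followed by a letter of~$I$, so $I=\cA$ by minimality. Thus the graph is connected.

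Each $x\in B_n$ determines the edge $x_{-1}^{(n)}x_0^{(n)}$, and all edges occur. When $\min_ih_n(i)>2L$, points whose edges share a vertex have $\varepsilon$-close images. Therefore $\operatorname{diam}F(B_n)\le2d\varepsilon$. Finally, $\pi M_{[0,n)}\be_i=\varphi(\Sigma^{h_n(i)}x)-\varphi(x)$ for $x\in B_n(i)$, and both points lie in~$B_n$.
\end{proof}

\subsection{The factor map}
Define continuous maps $\psi_n:X\to\RR^d$ by
\begin{equation}\label{e:psi}
M_{[0,n)}\psi_n(x)=k_n(x)\,\bu-\varphi(\Sigma^{-k_n(x)}x)=\bl(x_{[-k_n(x),0)})-\varphi(x).
\end{equation}
The two expressions agree by \eqref{e:phi}. The first gives $\langle\bh_n,\psi_n(x)\rangle=k_n(x)$. Let $\Phi_n(x)\in K_n$ be the class of the vector~\eqref{e:psi}. The second expression shows that $\Phi_n(\Sigma x)=\Phi_n(x)+\bu$ and that $\Phi_{n+1}(x)$ projects to~$\Phi_n(x)$. We obtain a factor map $\Phi=(\Phi_n):X\to K_\bs$. Knowing $\Phi_n(x)$ is the same as knowing $\psi_n(x)$ modulo~$\ZZ^d$.

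\begin{proposition}\label{p:mef}
Every eigenfunction of $(X,\Sigma)$ factors through~$\Phi$.
\end{proposition}

\begin{proof}
Let $F\circ\Sigma=F+\beta$. By Lemma~\ref{l:osc}, there is $n$ with $\operatorname{diam}F(B_n)<1/10$. Then $\beta\bh_n=\by+\mathbf r$ with $\by\in\ZZ^d$ and $\|\mathbf r\|<1/10$. For each $w\in\cL_\bs^{(n)}$, the number $\langle\mathbf r,\bl(w)\rangle$ is within $1/10$ of an integer. Adding a letter to $w$ changes it by less than $1/10$, so this integer is always~$0$. Letting $|w|\to\infty$ gives $\langle\mathbf r,\bu^{(n)}\rangle=0$, that is, $\beta=\langle\by,\bu^{(n)}\rangle$. Hence $F-\langle\by,\psi_n\rangle$ is invariant modulo~$1$, and therefore constant.
\end{proof}

\begin{lemma}\label{l:bounded}
If the level $n$ is $C$-regular, then $\|\psi_n\|\le R(C):=2C+dC^2$ on~$X$. If infinitely many levels are $C$-regular, then all fibers of $\Phi$ are finite.
\end{lemma}

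\begin{proof}
By density it suffices to consider $x=\Sigma^kx^*$ with $k\ge0$. Then \eqref{e:phi} and \eqref{e:psi} give $\psi_n(x)=k\bu^{(n)}-\bl(w)$ for some $w\in\cL_\bs^{(n)}$. By \eqref{e:bal} at level~$n$, we can write $\psi_n(x)=s\bu^{(n)}+\mathbf r$ with $\|\mathbf r\|\le C$. The scalar product with $\bh_n$ yields $|s|\le(1+dC)\max_ih_n(i)$. Since $\|\bu^{(n)}\|\le1/\min_ih_n(i)$, the bound follows.

On a fiber, $\psi_n$ thus takes at most $(2R(C)+1)^d$ values, and so does~$k_n$. The number $k_n(x)$ and the three letters $x^{(n)}_{[-1,1]}$ determine $x_j$ for $|j|\le\min_ih_n(i)$. Letting $n\to\infty$ along regular levels shows that a fiber has at most $d^3(2R(C)+1)^d$ points.
\end{proof}

\begin{lemma}\label{l:tiles}
We have $\cR(i)=\varphi(B_0(i))$, and this compact set is the closure of its interior. If $\bs$ is unimodular, then the tiles of $\cC_\one$ containing $\by\in\one^\bot$ correspond bijectively to the pairs $(\varphi(x),x_0)$ with $\Phi(x)=-\by$.
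\end{lemma}

\begin{proof}
Let $\omega$ be a limit word. The compact sets $\{x\in B_n:x_{[0,\infty)}=\omega\}$ are non-empty and nested. A point $x$ in their intersection has $\varphi(x)=\mathbf0$ by \eqref{e:strong}, so $\varphi(\Sigma^kx)=\pi\,\bl(\omega_{[0,k)})$. Minimality gives the first claim.

Let $V\subset X$ be clopen and non-empty. Finitely many sets $\Sigma^kV$ cover~$X$, so finitely many translates of $\varphi(V)$ cover~$\cR$. As $\Phi_0=-\varphi\bmod\ZZ^d$ maps onto~$K_0$, Baire's theorem shows that $\varphi(V)$ has interior points. This gives the second claim. The last one holds because $\Phi=\Phi_0$ in the unimodular case.
\end{proof}

\section{Linear relations along a finite fiber}

\subsection{Two lemmas on linear dependence}
Let $(X,T)$ be a minimal Cantor system. We say that $f\in C(X,\QQ)$ has \emph{mean} $\beta$ if its Birkhoff averages converge to $\beta$ at every point. Given $x^1,\dots,x^m\in X$, associate with any function $f:X\to\QQ$ the sequence
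\begin{equation}\label{e:E}
Ef=\Big(\sum_{b=1}^mf(T^kx^b)\Big)_{k\in\ZZ}.
\end{equation}

\begin{lemma}\label{l:indep}
Let $f_1,\dots,f_s\in C(X,\QQ)$ have means $\beta_1,\dots,\beta_s$, where $1,\beta_1,\dots,\beta_s$ are rationally independent. Then the sequences $E(f_i\circ T^k)$, $1\le i\le s$, $k\in\NN$, are linearly independent over~$\QQ$.
\end{lemma}

\begin{proof}
Let $t$ act on sequences by the shift. Suppose that $\sum_iP_i(t)Ef_i=0$, with $P_i\in\QQ[t]$ not all zero. Write $P_i=(t-1)^aQ_i$, where $a\ge0$ and $Q_i(1)\ne0$ for some~$i$. The sequence $\sum_iQ_i(t)Ef_i$ is bounded, rational, and annihilated by $(t-1)^a$. It is therefore a rational constant. But its mean $m\sum_iQ_i(1)\beta_i$ is irrational.
\end{proof}

Now let $\ba\in\RR^d$ have rationally independent coordinates, and let $\bh\in\ZZ^d$ satisfy $\langle\bh,\ba\rangle=1$. With $|\cdot|$ the Euclidean norm, put
\[
\varpi\bz=\bz-\langle\bh,\bz\rangle\ba,\qquad\cT(\varepsilon)=\{\bz\in\RR^d:|\varpi\bz|<\varepsilon\}.
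\]
Thus $\cT(\varepsilon)$ is a convex tube around~$\RR\ba$. In the following lemma, relations may only be translated within a fixed tube.

\begin{lemma}\label{l:thin}
Let $r>0$, and let $(g_\bz)_{\bz\in\ZZ^d}$ be elements of a $\QQ$-vector space. Suppose that for every $\varepsilon>0$ there is a non-zero function $c:\ZZ^d\to\QQ$ with finite support in $\cT(\varepsilon)$ such that
\begin{equation}\label{e:rel}
\sum_\bz c(\bz)\,g_{\bz+\bw}=0\qquad\text{for all }\bw\in\ZZ^d\cap\cT(r).
\end{equation}
Then the elements $g_\bz$ with $\bz\in\ZZ^d\cap\cT(r/2)$ span a space of finite dimension.
\end{lemma}

\begin{proof}
For $j\ge1$, choose such a function $c_j$ with support $S_j\subset\cT(2^{-j-3}r)$. Let $\eta$ be a non-zero linear form on~$\RR^d$. The group $\ZZ^d\cap\ker\eta$ spans a proper rational subspace, which does not contain~$\ba$. Hence $|\varpi\bz|$ is bounded away from $0$ on its non-zero elements, and $\eta$ is injective on $S_j$ for large~$j$. Injectivity on a finite set is an open condition on~$\eta$. By compactness of the unit sphere, there is $J$ such that every non-zero form is injective on one of $S_1,\dots,S_J$. Consider the polytope
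\[
\Delta=\operatorname{conv}S_1+\dots+\operatorname{conv}S_J\subset\cT(r/8),
\]
and let $V$ be the span of $\{g_\bz:\bz\in\ZZ^d\cap\Delta\}$. We show that $g_{\bz_0}\in V$ for every $\bz_0\in\ZZ^d\cap\cT(r/2)$.

Measure distances with the scalar product
\[
(\by,\by')=\langle\varpi\by,\varpi\by'\rangle+\kappa\langle\bh,\by\rangle\langle\bh,\by'\rangle,
\]
where $\kappa>0$ is so small that $\operatorname{dist}(\bz_0,\Delta)<3r/4$. Only finitely many $\bz\in\ZZ^d$ satisfy $\operatorname{dist}(\bz,\Delta)<3r/4$. We prove that $g_\bz\in V$ for all of them, by induction on the distance.

Let $\bz\notin\Delta$ be such a point, and let $\bq$ be the point of $\Delta$ nearest to it. The form $\eta=(\bz-\bq,\,\cdot\,)$ attains its maximum over $\Delta$ at~$\bq$. So $\bq=\bq_1+\dots+\bq_J$, where $\bq_i$ maximizes $\eta$ on $\operatorname{conv}S_i$. Choose $j$ such that $\eta$ is injective on~$S_j$. Then $\bq_j\in S_j$, and $\eta(\mathbf s)<\eta(\bq_j)$ for all other $\mathbf s\in S_j$. The integer vector $\bw=\bz-\bq_j$ satisfies
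\[
|\varpi\bw|\le|\varpi(\bz-\bq)|+|\varpi(\bq-\bq_j)|<3r/4+r/8<r.
\]
By \eqref{e:rel} for~$c_j$, the element $g_\bz$ is a linear combination of the $g_{\bz'}$ with $\bz'=\bz-\bq_j+\mathbf s$ and $\mathbf s\in S_j\setminus\{\bq_j\}$.

For such a~$\bz'$, the point $\bq'=\bq-\bq_j+\mathbf s$ lies in $\Delta$ and satisfies $\bz'-\bq'=\bz-\bq$. It does not maximize $\eta$ on~$\Delta$, so it is not the point of $\Delta$ nearest to~$\bz'$. Hence $\operatorname{dist}(\bz',\Delta)<\operatorname{dist}(\bz,\Delta)$, which completes the induction.
\end{proof}

\subsection{Local relations are equicontinuous}
Keep $\ba$ and $\bh$ as above, with $d\ge2$. Let $\rho:X\to\TT^d$ be continuous with $\rho\circ T=\rho+\ba$. Its image $G$ is a coset of an infinite closed subgroup, which we equip with the Euclidean metric and the Haar measure. Observe that
\begin{equation}\label{e:move}
\rho\circ T^{\langle\bh,\bz\rangle}=\rho-\varpi\bz\qquad(\bz\in\ZZ^d).
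\end{equation}
For small~$\varepsilon$, the integers $\langle\bh,\bz\rangle$ with $\bz\in\ZZ^d\cap\cT(\varepsilon)$ are exactly those $k$ for which $k\ba$ is at distance less than $\varepsilon$ from~$\ZZ^d$. In particular, they have bounded gaps.

\begin{proposition}\label{p:core}
Let $\cN$ be a submodule of $C(X,\QQ)$ with the following properties.
\begin{enumerate}
\item[(a)] Its rank is at most $d-1$.
\item[(b)] For each $\varepsilon>0$, it is spanned over $\QQ$ by indicator functions of sets whose image under $\rho$ has diameter less than~$\varepsilon$.
\item[(c)] It contains functions $f_1,\dots,f_{d-1}$ that have means which, together with~$1$, are rationally independent.
\end{enumerate}
Let $x^1,\dots,x^m\in X$ have the same image under~$\rho$, let $U\subset G$ be open, and let $g\in\cN$ satisfy
\begin{equation}\label{e:zero}
\sum_{b=1}^mg(T^kx^b)=0\qquad\text{whenever }\rho(T^kx^1)\in U.
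\end{equation}
Then $g$ is constant on each fiber of the maximal equicontinuous factor map that is contained in $\rho^{-1}(U)$.
\end{proposition}

\begin{proof}
Fix $y\in U$, and write $D(s)$ for the open ball of radius $s$ around $y$ in~$G$. Choose a small $r>0$ with $D(3r)\subset U$. Let $\chi$ be the indicator function of $\rho^{-1}(D(2r))$, and define $E$ by~\eqref{e:E}. For $H\ge1$, let $V_H$ be the $\QQ$-span of the functions
\[
\chi\cdot(g\circ T^{\langle\bh,\bz\rangle}),\qquad\bz\in\ZZ^d\cap\cT(r),\quad0\le\langle\bh,\bz\rangle<H.
\]
Since $\chi(T^kx^b)$ does not depend on~$b$, it follows from \eqref{e:move} and \eqref{e:zero} that $V_H\subset\ker E$.

\emph{Step 1: $\dim V_H=o(H)$.} Fix $\varepsilon>0$. Express $g,f_1,\dots,f_{d-1}$ by finitely many indicator functions as in~(b). Among these, choose a maximal family $\chi_1,\dots,\chi_s$ that is independent over $\QQ[t,t^{-1}]$. Then $s\le d-1$ by~(a), and some non-zero $P\in\QQ[t]$ multiplies each of $g,f_1,\dots,f_{d-1}$ into $\sum_j\QQ[t]\chi_j$.

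Let $W_H$ be the span of all $\chi_j\circ T^k$, $f_i\circ T^k$, and $g\circ T^k$ with $0\le k<H$. Division with remainder by $P$ shows that the functions $\chi_j\circ T^k$, $0\le k<H$, span a subspace of $W_H$ whose codimension is bounded independently of~$H$.

The product $\chi\cdot(\chi_j\circ T^k)$ equals $0$ or $\chi_j\circ T^k$, unless the set $\rho(\operatorname{supp}\chi_j)-k\ba$ meets both $D(2r)$ and its complement. By equidistribution, this happens for at most $(\lambda(\varepsilon)+o(1))H$ values $0\le k<H$. Here $\lambda(\varepsilon)$ is the measure of the set of points whose distance to $y$ lies in $[2r-\varepsilon,2r+\varepsilon]$, and $\lambda(\varepsilon)\to0$ as $\varepsilon\to0$. Consequently,
\[
\dim(W_H+\chi W_H)\le(d-1)(1+\lambda(\varepsilon))H+o(H).
\]
By Lemma~\ref{l:indep}, the image of this space under $E$ has dimension at least $(d-1)H$. The space contains~$V_H$, on which $E$ vanishes. Hence $\dim V_H\le(d-1)\lambda(\varepsilon)H+o(H)$. As $V_H$ does not depend on~$\varepsilon$, the claim follows.

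\emph{Step 2: finitely many local translates.} Let $0<\varepsilon<r$. The number of $\bz\in\ZZ^d\cap\cT(\varepsilon)$ with $0\le\langle\bh,\bz\rangle<H$ grows at least linearly in~$H$. By Step~1, there is a non-zero $c:\ZZ^d\to\QQ$ with finite support in $\cT(\varepsilon)$ such that
\[
\sum_\bz c(\bz)\,g\circ T^{\langle\bh,\bz\rangle}=0\qquad\text{on }\rho^{-1}(D(2r)).
\]
Let $g_\bz$ be the restriction of $g\circ T^{\langle\bh,\bz\rangle}$ to $Y=\rho^{-1}(D(r))$. For $\bw\in\ZZ^d\cap\cT(r)$, the map $T^{\langle\bh,\bw\rangle}$ sends $Y$ into $\rho^{-1}(D(2r))$. So \eqref{e:rel} holds. By Lemma~\ref{l:thin}, the functions $g_\bz$ with $\bz\in\cT(r/2)$ span a space of finite dimension. They are thus determined by their values at finitely many points. These values lie in the finite set $g(X)$, so only finitely many of these functions are distinct.

\emph{Step 3: almost periodicity.} Let $\theta:G\to\RR$ be continuous with support in $D(r/2)$ and $\theta(y)=1$. Put $F=(\theta\circ\rho)\,g$. For $\bz\in\ZZ^d\cap\cT(r/2)$, the function $F\circ T^{\langle\bh,\bz\rangle}$ vanishes outside $Y$ and equals $\theta(\rho-\varpi\bz)\,g_\bz$ on~$Y$. By Step~2 and uniform continuity of~$\theta$, these functions form a totally bounded set. The times $\langle\bh,\bz\rangle$ have bounded gaps, so the whole orbit of $F$ is totally bounded. Thus $F$ factors through the maximal equicontinuous factor. Since $F=g$ on $\rho^{-1}(y)$, the proof is complete.
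\end{proof}

\subsection{Fibers of least cardinality}
The next lemma is a standard fact from the theory of the coincidence rank; compare~\cite{BKe}. We include its short proof.

\begin{lemma}\label{l:sheets}
Let $\Phi:X\to K$ be the maximal equicontinuous factor map, and let $\{x^1,\dots,x^m\}$ be a fiber of least cardinality, with $2\le m<\infty$. Then there are $g\in C(X,\QQ)$ and an open neighborhood $\Omega$ of $\Phi(x^1)$ with the following property. Whenever $\Phi(T^kx^1)\in\Omega$, the values $g(T^kx^1),\dots,g(T^kx^m)$ have sum zero and are not all equal.
\end{lemma}

\begin{proof}
Let $\delta$ be the infimum of $\operatorname{dist}(T^kx^a,T^kx^b)$ over $k\in\ZZ$ and $a\ne b$. Suppose that $\delta=0$. Let $O_\varepsilon\subset K$ be the open set of points whose fiber can be covered by $m-1$ open sets of diameter less than~$\varepsilon$. By uniform continuity, it contains $\Phi(T^kx^1)$ for all $k$ in arbitrarily long intervals. It is therefore dense. By Baire's theorem, some point lies in all sets $O_{1/j}$, and its fiber has fewer than $m$ elements. This contradiction shows that $\delta>0$.

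Choose disjoint clopen neighborhoods $V_a$ of the points $x^a$, of diameter less than~$\delta$. Put $\Omega=K\setminus\Phi(X\setminus\bigcup_aV_a)$. If $\Phi(T^kx^1)\in\Omega$, then each $V_a$ contains exactly one of the points $T^kx^b$. So we can take $g=1_{V_1}-1_{V_2}$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:1}}
Assertion (i) is Proposition~\ref{p:mef}. To prove~(ii), suppose that the least cardinality $m$ of a fiber satisfies $2\le m<\infty$. Take $x^1,\dots,x^m$, $g$, and $\Omega$ from Lemma~\ref{l:sheets}. For $n_0\in\NN$, set
\[
\rho=\psi_{n_0}\bmod\ZZ^d,\qquad\ba=\bu^{(n_0)},\qquad\bh=\bh_{n_0}.
\]
If $n_0$ is large enough, there is a non-empty open set $U_0\subset G$ with $\rho^{-1}(U_0)\subset\Phi^{-1}(\Omega)$.

Let $\cN_n$ be the module generated by the $d$ functions $1_{B_n(i)}$. Both the sets $B_n(i)$ and the sets $\Sigma^{h_n(i)}B_n(i)$ partition~$B_n$, so
\begin{equation}\label{e:tower}
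\sum_{i\in\cA}(1-t^{-h_n(i)})\,1_{B_n(i)}=0.
\end{equation}
Hence $\cN_n$ has rank at most $d-1$, and so does the increasing union $\cN=\bigcup_n\cN_n$. This module satisfies condition (b) of Proposition~\ref{p:core}, since $\operatorname{diam}\rho(B_n)\to0$ by Lemma~\ref{l:osc}. It satisfies~(c) with $f_i=1_{B_0(i)}$, whose mean is~$u_i$.

The function $g$ need not belong to~$\cN$, so we modify it. Choose $L$ such that $g(x)$ depends only on $x_{[-L,L]}$. Choose a non-empty open set $U\subset U_0$ whose closure avoids the points $j\ba$, $|j|\le L$. As $\rho(B_n)$ shrinks to $\rho(x^*)=\mathbf0$, the set $Z=\bigcup_{|j|\le L}\Sigma^jB_n$ is disjoint from $\rho^{-1}(U)$ for large~$n$. The complement of $Z$ is a union of atoms of~$\mathcal P_n$, and $g$ is constant on each of them. Thus $g'=g\cdot1_{X\setminus Z}$ belongs to $\cN$ and agrees with $g$ on $\rho^{-1}(U)$.

Now $g'$ satisfies \eqref{e:zero}. By Proposition~\ref{p:core}, $g$ is constant on the fiber $\{T^kx^1,\dots,T^kx^m\}$, where $T=\Sigma$, whenever $\rho(T^kx^1)\in U$. Such $k$ exist by minimality, and this contradicts Lemma~\ref{l:sheets}. So (ii) holds.

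Assertion (iii) follows from (ii) and Lemma~\ref{l:bounded}. Assertion (iv) follows from (ii) and Lemma~\ref{l:tiles}, because one-point fibers lie over a dense set. \qed

\subsection{Proof of Theorem~\ref{t:2}}
Since $X$ is a Cantor set, an eigenfunction with eigenvalue $\beta$ lifts to a continuous function $F:X\to\RR$. Then $\beta+F-F\circ T$ is continuous, integer-valued, and has mean~$\beta$. Hence $\cN=C(X,\QQ)$ satisfies condition (c) of Proposition~\ref{p:core}. Condition (a) is assumed, and (b) holds for every continuous~$\rho$. Lemma~\ref{l:indep} and (a) also show that the group of additive eigenvalues has rank exactly~$d$.

Suppose that the conclusion fails, and take $g$ and $\Omega$ from Lemma~\ref{l:sheets}. The set $\Omega$ contains a neighborhood of $\Phi(x^1)$ defined by finitely many eigenfunctions. Their eigenvalues and $1,\beta_1,\dots,\beta_{d-1}$ generate a free abelian group of rank~$d$. Let the coordinates of $\ba$ be a basis of this group, and let $\rho$ be a corresponding vector of eigenfunctions. Then $\langle\bh,\ba\rangle=1$ for some $\bh\in\ZZ^d$, and $\rho^{-1}(U)\subset\Phi^{-1}(\Omega)$ for some open neighborhood $U$ of $\rho(x^1)$. Proposition~\ref{p:core} shows that $g$ is constant on $\{x^1,\dots,x^m\}$, a contradiction.

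If the topological rank is at most~$d$, then there is a refining sequence of Kakutani--Rokhlin partitions with at most $d$ towers that generates the topology. The relation \eqref{e:tower} then gives the rank bound. If $X$ is a shift and $s$ functions of $x_{[-L,L]}$ are independent over $\QQ[t,t^{-1}]$, then $sH\le p_X(H+2L)$ for all~$H$. Thus $s\le\liminf_np_X(n)/n$. \qed

\section{Tilings and pure discrete spectrum}

\subsection{Proof of Theorem~\ref{t:3}}
As in \cite{BST23,FN,BMNST}, we transfer coincidences from one directive sequence to another. Here they are supplied by Theorem~\ref{t:1}. Objects associated with $\bt$ carry a tilde. We only consider levels $\ell$ as in the statement, and integers $n$ satisfying~\eqref{e:acc}.

\emph{Step 1: Property PBI and regular levels.} A block with positive incidence matrix occurs infinitely often in~$\bs$, and invertible matrices have no zero row. So $\bs$ is primitive. Its language is balanced because some $\cL_\bs^{(n+\ell)}$ is.

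Suppose that $\langle\by,\bu\rangle=0$ for some $\by\in\ZZ^d\setminus\{\mathbf0\}$. By \eqref{e:bal}, the vectors $\by_k=\tr{M}_{[0,k)}\by$ lie in a finite subset of $\ZZ^d\setminus\{\mathbf0\}$. For each $\by'$ in this set, the coordinates of $\tr{\tilde M}_{[0,\ell)}\by'$ are $\langle\by',\tilde\bu\rangle\tilde h_\ell(i)+O(1)$, which tend to infinity in absolute value. This contradicts $\by_{n+\ell}=\tr{\tilde M}_{[0,\ell)}\by_n$. Thus $\bs$ has Property PBI.

Write $P=\tilde M_{[0,\ell)}$. For large~$\ell$, the column $P\be_i$ lies coordinatewise between $\frac12\tilde h_\ell(i)\tilde\bu$ and $2\tilde h_\ell(i)\tilde\bu$. Since $h_{n+\ell}(i)=\langle\bh_n,P\be_i\rangle$, the level $n+\ell$ is $4C$-regular for~$\bs$. By Lemma~\ref{l:bounded},
\begin{equation}\label{e:R}
\|\psi_{n+\ell}\|\le R(4C).
\end{equation}

\emph{Step 2: a forced word.} By Theorem~\ref{t:1}~(iii), some $\tilde x\in X_\bt$ is alone in its fiber, and so are its shifts. Choose $J$ such that every letter occurs at least $\|\tilde\varphi(\tilde x)\|+2$ times in each of $\tilde x_{[-J,0)}$ and $\tilde x_{[0,J)}$. By compactness, there are $\ell_0$ and $\varepsilon>0$ such that, for $x'\in X_\bt$ and $|s|\le J$,
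\begin{equation}\label{e:force}
\operatorname{dist}\big(\tilde\Phi_{\ell_0}(x'),\tilde\Phi_{\ell_0}(\Sigma^s\tilde x)\big)<\varepsilon\quad\Longrightarrow\quad x'_0=\tilde x_s\ \text{ and }\ \|\tilde\varphi(x')-\tilde\varphi(\Sigma^s\tilde x)\|<\tfrac18.
\end{equation}
Let $\ell\ge\ell_0$ be large, and put $\delta=\|\tilde\pi P\|+\max_{\tilde B_\ell}\|\tilde\varphi\|>0$. By \eqref{e:strong}, $\delta\to0$ as $\ell\to\infty$. The implied constants below depend only on $C$, $d$, and~$J$. Define the non-empty open set
\[
U=\big\{\psi\in\TT^d:\ \operatorname{dist}(P\psi,\tilde\Phi_\ell(\tilde x))<\delta\text{ in }\RR^d/P\ZZ^d\big\}.
\]
It depends on $\ell$ but not on~$n$.

Let $x\in X_\bs$ satisfy $\psi_{n+\ell}(x)\bmod\ZZ^d\in U$, and put $\xi=P\psi_{n+\ell}(x)$. Then $\langle\one,\xi\rangle=j+O(\delta)$ for an integer~$j$, and $\tilde\pi\xi=O(\delta)$ by~\eqref{e:R}. Hence
\begin{equation}\label{e:xi}
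\xi=j\tilde\bu+O(\delta),\qquad j\tilde\bu\equiv\tilde\Phi_\ell(\tilde x)+O(\delta)\pmod{P\ZZ^d}.
\end{equation}
Consider the word $y=\tau_{[0,\ell)}(x^{(n+\ell)})$ and its broken line, with vertices $\bv_0=\mathbf0$ and $\bv_{k+1}=\bv_k+\be_{y_k}$ for $k\in\ZZ$. Let $|s|\le J$. By \eqref{e:R}, we have $j=O(\max_i\tilde h_\ell(i))$. As $\ell$ is $C$-regular for~$\bt$, position $j+s$ of $y$ lies in a block $\tau_{[0,\ell)}(i)$ that is $O(1)$ blocks away from the origin. This block starts at a vertex $P\bz$, with $\bz\in\ZZ^d$ and $\bz=O(1)$.

Put $k=j+s-\langle\one,P\bz\rangle$, and choose any $x'\in\Sigma^k\tilde B_\ell(i)$. Then $x'_0=y_{j+s}$. Since $\tilde\pi P\bz=O(\delta)$, formulas \eqref{e:psi}, \eqref{e:xi}, and \eqref{e:phi} give
\begin{gather*}
\tilde\Phi_\ell(x')\equiv k\tilde\bu+O(\delta)\equiv(j+s)\tilde\bu+O(\delta)\equiv\tilde\Phi_\ell(\Sigma^s\tilde x)+O(\delta)\pmod{P\ZZ^d},\\
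\tilde\varphi(x')=\tilde\pi(\bv_{j+s}-P\bz)+O(\delta)=\bv_{j+s}-(j+s)\tilde\bu+O(\delta).
\end{gather*}
We now fix a sufficiently large~$\ell$. Then \eqref{e:force} and \eqref{e:xi} show that, for all $n$ and $x$ as above,
\begin{equation}\label{e:word}
y_{[j-J,j+J)}=\tilde x_{[-J,J)}\qquad\text{and}\qquad\|\bv_j-\xi-\tilde\varphi(\tilde x)\|<\tfrac14.
\end{equation}

\emph{Step 3: agreement on a fiber.} The class of $\bw=\bv_j-\xi$ modulo $\ZZ^d$ depends only on $\Phi(x)$. By \eqref{e:word}, the same is true of $\bw$ itself. We have $x=\Sigma^{k_{n+\ell}(x)}\sigma_{[0,n)}(y)$ and $k_{n+\ell}(x)=\langle\bh_n,\xi\rangle$. So the image of the letter $y_j$ starts at position $\langle\bh_n,\bw\rangle$ of~$x$.

By \eqref{e:word}, all points in the fiber of $x$ therefore contain the word $\sigma_{[0,n)}(\tilde x_{[-J,J)})$ at the same position. Put $H_n=\langle\bh_n,\one\rangle$. Since $|\langle\bh_n,\bw\rangle|\le(\|\tilde\varphi(\tilde x)\|+1)H_n$, the choice of $J$ ensures that this occurrence covers $[-H_n,H_n)$.

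\emph{Step 4: measure.} Let $A_k\subset K_\bs$ be the open set of points whose fiber consists of words that all agree on $[-k,k)$. View $K_{n+\ell}$ as a subgroup of $\TT^d$, as in Section~\ref{s:group}. If $H_n\ge k$, then Step~3 shows that the Haar measure of $A_k$ is at least that of $U\cap K_{n+\ell}$ in~$K_{n+\ell}$.

The Fourier coefficients of the Haar measure of $K_{n+\ell}$ vanish outside $\ZZ\bh_{n+\ell}$. These measures thus converge weakly to the Lebesgue measure on $\TT^d$ as $n\to\infty$. Hence every $A_k$ has measure at least $\operatorname{Leb}(U)>0$, and so does the decreasing intersection $\bigcap_kA_k$. This intersection is the set of points with a one-point fiber. It is invariant, so it has full measure by ergodicity.

Finally, let $\bs$ be unimodular. By Lemma~\ref{l:tiles}, $\cC_\one$ is a tiling. As it is a locally finite covering by closed sets, a boundary point of one tile lies in a second tile. The boundaries therefore have measure zero. For almost every~$x$, the orbit of $\varphi(x)$ under the toral translation by $\pi\be_1$ visits $\cR(i)$ exactly at the times $k$ with $x_k=i$. So $\cR(i)$ is a bounded remainder set by~\eqref{e:bal}. \qed

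\subsection{Proof of Corollary~\ref{c:1}}
(a) The sequence has Property PBI. If $n$ is suitable for $\ell$ and $n'$ is suitable for $n+\ell$, then $n+n'$ is suitable for~$\ell$. So each $\ell$ admits infinitely many~$n$. Choose $\ell_1$ with $M_{[0,\ell_1)}$ positive. The corresponding levels $n+\ell_1$ are $C'$-regular for some fixed $C'\ge C$. Thus Theorem~\ref{t:3} applies with $\bt=\bs$.

(b) Let $M$ be the common matrix, and let $\bu$ be its normalized Perron--Frobenius eigenvector. The coordinates of $\bu$ are rationally independent by irreducibility, and $\|\pi M^n\|$ decays exponentially. By \eqref{e:sum} and the Perron--Frobenius theorem, all sequences of substitutions with matrix $M$ have Property PBI, and all their levels are $C$-regular for a common~$C$. There are only finitely many such substitutions. Take for $\bt$ any accumulation point of the shifts of~$\bs$.

(c) Mark the positions $n$ of $\bs$ for which $\cL_\bs^{(n)}$ is $C$-balanced. Some limit of the empirical measures of the marked sequence gives positive mass to the marks. By Poincar\'e's recurrence theorem, the shifts of this sequence accumulate on a marked sequence $\bt$ with infinitely many marks. For each marked~$\ell$, \eqref{e:acc} holds for infinitely many~$n$. Any two words of $\cL_\bt^{(\ell)}$ belong to one of the corresponding languages $\cL_\bs^{(n+\ell)}$, so $\cL_\bt^{(\ell)}$ is $C$-balanced. The matrices are positive and finite in number. Hence $\bt$ is primitive with balanced language, and the marked levels are $C'$-regular for a fixed~$C'$.

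It remains to check rational independence for~$\bt$. Balance provides a continuous solution $\tilde\varphi$ of the first equation in~\eqref{e:phi}. By properness, the points of $\tau_{[0,\ell)}(X_\bt^{(\ell)})$ agree on an interval $[0,L_\ell]$ with $L_\ell\to\infty$. The first paragraph of the proof of Lemma~\ref{l:osc} shows that the oscillation of $\tilde\varphi$ on these sets tends to~$0$. Thus $\tilde\pi\tilde M_{[0,\ell)}\to0$. If $\by\in\ZZ^d$ is orthogonal to~$\tilde\bu$, then the integer vectors $\tr{\tilde M}_{[0,\ell)}\by$ tend to~$\mathbf0$, and $\by=\mathbf0$ by invertibility.

(d) For a finite block $w$ of substitutions and $C\in\NN$, let $Z(w,C)$ be the set of sequences $\bs$ that start with $w$ and have $C$-balanced language $\cL_\bs^{(|w|)}$. These are countably many Borel sets. Almost every $\bs$ therefore returns infinitely often to each of them that contains it. Suppose that such a $\bs$ has Property PBI. Choose $\ell_1$ with $M_{[0,\ell_1)}$ positive, and $C$ with $\bs\in Z((\sigma_0,\dots,\sigma_{\ell_1-1}),C)$. The returns to this set give infinitely many $C'$-regular levels~$\ell$, for a fixed integer~$C'$. The returns to $Z((\sigma_0,\dots,\sigma_{\ell-1}),C')$ then give \eqref{e:acc} with $\bt=\bs$. \qed

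\section{Examples on two letters}

In this section we prove Theorem~\ref{t:4}. We use positive unimodular $2\times2$ matrices. Their products have no rational eigenvalue, so the directive sequences are primitive and algebraically irreducible. Choose a probability vector $\bu\in\bigcap_nM_{[0,n)}\RR_{\ge0}^2$, and put $\bu^{(n)}=M_{[0,n)}^{-1}\bu$. We identify $\one^\bot$ with $\RR$ by the first coordinate. Then $\ZZ^2\cap\one^\bot$ becomes~$\ZZ$, and
\begin{equation}\label{e:det}
|\pi M_{[0,n)}\by|=|\det(\by,\bu^{(n)})|.
\end{equation}

\subsection{A recurrent sequence with infinite fibers}
For integers $a_n\ge2$, let
\[
\sigma_n:\quad1\mapsto1^{a_n+1}2^{a_n},\qquad2\mapsto1^{a_n}2^{a_n-1}.
\]
The number $q_n=h_n(2)\ge2^n$ depends only on $a_0,\dots,a_{n-1}$. We have $q_n\le h_n(1)\le2q_n$ and $u_2^{(n)}\le u_1^{(n)}\le2u_2^{(n)}$. As $\langle\bh_n,\bu^{(n)}\rangle=1$, this yields
\[
\frac1{5q_n}\le\delta_n:=|\pi M_{[0,n)}\be_1|\le\frac1{q_n},\qquad|\pi M_{[0,n)}\be_2|\le\frac1{q_n}.
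\]
Put $N_j=2^{j+1}-1$. Starting from $a_0=10$, define for $j\ge0$
\[
a_{N_j+n}=a_n\quad(0\le n<N_j),\qquad a_{2N_j}=\lceil5\cdot2^{-j}q_{2N_j}\rceil.
\]
Then $\bs$ is recurrent. Since $q_{N_j+n}\ge q_{N_j}q_n$ for $n<N_j$, the sums $s_j=\sum_{n<N_j}a_n/q_n$ satisfy $s_{j+1}\le(1+2^{-j})s_j+6\cdot2^{-j}$. They are therefore bounded, and $\cL_\bs$ is balanced by~\eqref{e:sum}.

For integers $0\le c_k\le a_k$, the word $\sigma_{[0,n-1)}(1^{c_{n-1}})\cdots\sigma_0(1^{c_1})\,1^{c_0}$ is a prefix of the limit word $\lim_n\sigma_{[0,n)}(1)$. Thus $\cR$ contains all sums $\sum_nc_n\,\pi M_{[0,n)}\be_1$. These sums form a translate of
\[
I=\Big\{\sum_{n\in\NN}c_n\delta_n:\ c_n\in\{0,\dots,a_n\}\Big\}.
\]
Given~$n$, choose $j$ with $N_j-1\le n<2N_j$. Then $n\ge j$, so
\[
\delta_n\le2^{-j}\le a_{2N_j}\delta_{2N_j}\le\sum_{k>n}a_k\delta_k.
\]
By the greedy algorithm, $I$ is therefore the whole interval $[0,\sum_na_n\delta_n]$. Its length is at least $a_0\delta_0\ge2$. Hence every point of $\RR$ lies in at least two tiles of~$\cC_\one$. By Lemma~\ref{l:tiles}, no fiber of $\Phi$ is a single point. By Theorem~\ref{t:1}~(ii), all fibers are infinite. This proves Theorem~\ref{t:4}~(i).

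\subsection{A uniformly balanced sequence without measurable conjugacy}
This construction is in the spirit of Anosov and Katok~\cite{AK}. Let $a_n=2^{n+5}$, let $W_n=(12)^{a_n}1$, and define
\[
\sigma_n(2)=(W_n\,11\,W_n\,22)^{a_n}\,12,\qquad\sigma_n(1)=\sigma_n(2)\,W_n\,12.
\]
Put $\bv=\be_1-\be_2$ and $\bw_n=\bl(W_n12)=\tr{(a_n+2,a_n+1)}$. The columns of $M_{\sigma_n}$ are $(2a_n+1)\bw_n+\one$ and $2a_n\bw_n+\one$. Hence $\det M_{\sigma_n}=1$ and $M_{\sigma_n}\bv=\bw_n$. Moreover, $h_n(2)\le h_n(1)\le2h_n(2)$.

Each prefix $p$ of $\sigma_n(1)$ satisfies $\bl(p)=s\bw_n+O(1)$ for some real $s\in[0,2a_n+1]$, with an absolute implied constant. The vector $\bu^{(n)}$ is a multiple of $s'\bw_n+\one$ for some $s'\in[2a_n,2a_n+1]$. So $\bl(p)$ is at distance $O(1)$ from $\RR\bu^{(n)}$. By \eqref{e:det}, the $n$-th term of \eqref{e:sum} is $O(\|\bu^{(n)}\|)=O(2^{-n})$. The same estimate applies to each shift of~$\bs$. Thus all levels are $C$-regular for some~$C$.

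Fix $n$ and $x=\sigma_{[0,n)}(y)\in B_n$. For $0\le k\le n$, let $\gamma_k$ be the broken line in $\ZZ^2$ of the word $\sigma_{[k,n)}(y)$, with its vertex of index $0$ at the origin. Put $\gamma'_k=\gamma_k+M_{[k,n)}\bv$. Call an edge $e$ of $\gamma_k$ \emph{shadowed} if $e+\bv$ or $e-\bv$ is an edge of~$\gamma'_k$. All edges of $\gamma_n$ are shadowed.

Consider a shadowed edge of $\gamma_{k+1}$, of type $i$ and starting at~$\bz$. It gives rise to the subpath $\Gamma$ of $\gamma_k$ that starts at $M_{\sigma_k}\bz$ and spells $\sigma_k(i)$. For one choice of sign, $\Gamma\pm\bw_k$ is a subpath of~$\gamma'_k$. The first $2a_k$ copies of $W_k$ in the definition of $\sigma_k(i)$ start at the vertices
\[
M_{\sigma_k}\bz+j\bw_k+(j\bmod2)\,\bv\qquad(0\le j<2a_k).
\]
For $0<j<2a_k-1$, the translate of copy $j\mp1$ by $\pm\bw_k$ is the translate of copy $j$ by $\bv$ or~$-\bv$. All edges of these copies $j$ are therefore shadowed. This leaves at most $10a_k+7$ edges of $\Gamma$ out of at least $4a_k^2$, a proportion of at most $3/a_k$.

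Give an edge of type $i$ in $\gamma_k$ the weight $h_k(i)$. The total weight of $\Gamma$ equals the weight of the edge it comes from, and we lose at most a proportion $6/a_k$ of it. Since $\sum_k6/a_k<1/2$, at least half of the edges of $\gamma_0$ in each block $\sigma_{[0,n)}(i)$ are shadowed.

Put $\bz_n=M_{[0,n)}\bv$ and $m_n=\langle\one,\bz_n\rangle$. Write $\gamma(j)$ for the vertex of $\gamma_0$ with coordinate sum~$j$. If the edge starting there is shadowed, then $\gamma(j-m_n)+\bz_n=\gamma(j)\pm\bv$. Applying $\pi$ gives
\[
\varphi(\Sigma^jx)-\varphi(\Sigma^{j-m_n}x)=\pi\bz_n\mp1.
\]
Every orbit meets~$B_n$, and $\pi\bz_n\to0$ by~\eqref{e:strong}. For every invariant probability measure~$\mu$, we conclude that
\[
\liminf_{n\to\infty}\int|\varphi-\varphi\circ\Sigma^{-m_n}|\,d\mu\ge\frac12.
\]
On the other hand, $m_n\bu=\bz_n-\pi\bz_n$ tends to $0$ in~$K_\bs$. Translation is continuous in $L^1(K_\bs)$, so $\varphi$ cannot agree $\mu$-almost everywhere with a measurable function of~$\Phi$. Thus $\Phi$ is not a measurable conjugacy, and $\cC_\one$ is not a tiling by Lemma~\ref{l:tiles}. This proves Theorem~\ref{t:4}~(ii). \qed

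\end{document}
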